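# The Limit Distribution of the Kiefer–Wolfowitz and Heckman–Singer Estimators

Claude

*Autonomous unpublished manuscript*

**Abstract.** Models with unobserved heterogeneity are often estimated by maximizing the likelihood jointly over a structural parameter and an unknown mixing distribution. This estimator has been known to be consistent since 1956, but its limit distribution has been found only in special models. We derive it, for every true mixing distribution, in a class that contains the mixed proportional hazard model with bounded heterogeneity and the random effects logit model with unrestricted heterogeneity. If the mixing distribution has infinite support, the estimator is asymptotically normal and efficient, and profile likelihood ratios are asymptotically chi-squared. No least favorable direction, source condition, or smoothness of the mixing distribution is required. If the support is finite, the rate is still $\sqrt n$ and the limit is a Gaussian projection on a cone. The proof treats nonnegativity of the mixing distribution as a shape restriction, and studies the resulting local parameter space through an order seminorm.

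## 1 Introduction

Kiefer and Wolfowitz (1956) proposed to estimate a structural parameter $\theta$ together with the distribution $G$ of an unobserved individual effect, without a parametric model for $G$. They proved that the maximum likelihood estimator $(\hat\theta,\hat G)$ is consistent. Heckman and Singer (1984) brought the method to duration analysis, where it became a standard tool. Its rate of convergence and limit distribution in that setting have remained open; see, for instance, the discussion in Hausman and Woutersen (2014).

There are two obstacles. First, $G\ge0$ is a continuum of inequality restrictions. The estimate $\hat G$ can be taken to be discrete (Lindsay, 1983), so almost all of these restrictions bind at the estimate even if none binds at the truth. Second, recovering $G$ is severely ill-posed. The projection of the score for $\theta$ on the nuisance tangent space need not be the score of any perturbation of $G$.

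We overcome both obstacles for kernels that satisfy a simple recursion in the heterogeneity variable. Under regularity conditions, if $\theta$ is identified and the efficient information is nonsingular, then $\sqrt n(\hat\theta-\theta_0)$ converges in law whatever the true distribution $G_0$ may be. If $G_0$ has infinite support, the limit is the efficient normal law. In that case, plugging in $(\hat\theta,\hat G)$ also estimates the mean of every square integrable function efficiently.

Our starting point is the approach of Chernozhukov, Newey and Santos (2015) to tests of shape restrictions. They approximate a constrained criterion over a local parameter space that changes with $n$. To decide which inequalities are within sampling error of binding, they use the order unit of an AM space, which converts bounds in norm into bounds in order. We also keep the $n$-dependent local parameter space. We replace multiples of the order unit by all nonnegative functions whose $G$-integral can be estimated by a sample mean, and charge each for its noise and its slack. This produces a lattice seminorm. The main step shows that the directions which are neither free nor pinned down by the constraint form a set of bounded complexity, uniformly in $n$.

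The closest earlier result is due to van der Vaart (1996), who proved efficiency when the efficient score is the score of a submodel through the estimator. He verified this for paired exponential, errors-in-variables, and scale mixture models. The profile likelihood theory of Murphy and van der Vaart (2000) likewise relies on least favorable submodels. Lindsay, Clogg and Grego (1991) treated the Rasch model, and Lambert and Tierney (1984) the probabilities of a Poisson mixture. Wong and Severini (1991) and Shen (1997) perturb an estimator toward a point near the truth, a device we also use. Their arguments require the least favorable direction to exist, or to be approximable fast enough to offset the estimation error. We need no such rate.

For the duration model, Hahn (1994) showed that the information is singular with a Weibull baseline hazard, and Ridder and Woutersen (2003) gave conditions under which it is nonsingular. Recent work on the nonparametric estimator concerns adaptation to finitely supported mixing distributions (Zhang and Volgushev, 2026) and local Hellinger rates (Han, Martínez León and Qian, 2026). Our treatment of finite support follows the tradition of Chernoff (1954) and Azaïs, Gassiat and Mercadier (2009). The principal contribution is the case of infinite support.

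The results have limits. Heterogeneity is scalar, and the asymptotics are for fixed $G_0$. In the continuous time duration model we assume a bounded observation window and a known upper bound on the heterogeneity. The Gaussian application also needs a known bound, while the logit application does not.

Section 2 states the result for durations. Section 3 develops the general theory, and Section 4 gives two further applications. All proofs are in the appendix.

## 2 Application to Duration Analysis

Consider a duration $T^*$, covariates $W$, and unobserved heterogeneity $V$. Fix knots $0=\tau_0<\dots<\tau_k<\infty$. Given $(W,V)$, the hazard of $T^*$ is $V\lambda_\theta(t,W)$, where
$$\lambda_\theta(t,W)=\exp(\gamma_j+\beta'W)\quad\text{for }t\in(\tau_{j-1},\tau_j],\qquad \gamma_1=0,$$
and $\theta=(\gamma_2,\dots,\gamma_k,\beta)$. Let $\Lambda_\theta(t,W)=\int_0^t\lambda_\theta(u,W)du$. For a censoring time $T^c$, we observe i.i.d. copies of $W$, $Y=\min(T^*,T^c)$ and $D=1\{T^*\le T^c\}$. The Heckman–Singer estimator maximizes
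$$\sum_{i=1}^n\log\int\{z\lambda_\theta(Y_i,W_i)\}^{D_i}e^{-z\Lambda_\theta(Y_i,W_i)}dG(z)$$
over $\theta\in\Theta$ and all distributions $G$ on a compact interval $Z\subset[0,\infty)$.

**Assumption 2.1.** (i) $V$ has law $G_0\neq\delta_0$ on $Z$ and is independent of $(W,T^c)$, and $T^*$ and $T^c$ are independent given $(W,V)$; (ii) $T^c\le\tau_k$ and $P(T^c>\tau_{k-1}|W)>0$ almost surely; (iii) $W$ is bounded with nonsingular covariance, and $\beta_0\ne0$; (iv) $\Theta$ is compact and convex, with $\theta_0$ in its interior.

The covariates may be discrete, and $G_0$ need not have a density.

**Theorem 2.1.** *Under Assumption 2.1, the efficient information $\mathcal I$ is nonsingular and $\sqrt n(\hat\theta-\theta_0)$ converges in law. If $G_0$ has infinite support, the limit is $N(0,\mathcal I^{-1})$, and the profile likelihood ratio statistic for a true hypothesis fixing $r$ coordinates of $\theta$ converges to $\chi^2_r$.*

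**Remark 2.1.** The proof covers any hazard $\lambda_\theta(t,W)=\exp\{\theta'b(t,W)\}$ with $b$ bounded, provided $\theta_0$ is identified and $\mathcal I$ is nonsingular. This includes spline baselines and external time-varying covariates.

## 3 General Analysis

Let $k_\theta(\cdot,z)$ be probability densities indexed by $\theta\in\Theta\subset\mathbf R^d$ and by $z$ in a compact interval $Z$. We allow $d=0$. For $G$ in the set $\mathcal G$ of distributions on $Z$, put $p_{\theta,G}=\int k_\theta(\cdot,z)dG(z)$ and
$$\ell_n(\theta,G)=\sum_{i=1}^n\log p_{\theta,G}(X_i),\qquad pl_n(\theta)=\max_{G\in\mathcal G}\ell_n(\theta,G).$$
Let $(\hat\theta,\hat G)$ be any maximizer of $\ell_n$. The true law is $P$, with density $p_0=p_{\theta_0,G_0}$. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product of $L^2(P)$, and $\mathbb G_n=\sqrt n(\mathbb P_n-P)$ for the empirical process.

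### 3.1 Main Results

Set $\kappa_\theta(x,z)=k_\theta(x,z)/p_0(x)$. Throughout, $F\ge1$ is a function with finite moments of all orders under $P$.

**Assumption 3.1.** (i) The $X_i$ are i.i.d. with density $p_0>0$, and $\Theta$ is compact and convex with $\theta_0$ in its interior; (ii) Each $\kappa_\theta(x,\cdot)$ extends holomorphically to a fixed complex neighborhood of $Z$, where it is bounded by $F(x)$; (iii) For $z\in Z$, the map $\theta\mapsto\kappa_\theta(x,z)$ is twice continuously differentiable, with both derivatives bounded by $F(x)$.

Write $\kappa_z=\kappa_{\theta_0}(\cdot,z)$, and $\dot\kappa_z$ for its gradient in $\theta$. For a signed measure $\nu$, let $A\nu=\int\kappa_zd\nu$ and $\dot A\nu=\int\dot\kappa_zd\nu$. The score for $\theta$ is $s=\dot AG_0$.

Let $\mathcal C$ be the closed convex cone, and $\mathcal T$ the closed linear space, generated by $\{\kappa_z-1:z\in Z\}$. Denote by $w$ the coordinatewise projection of $s$ on $\mathcal T$, and set
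$$\tilde s=s-w,\qquad \mathcal I=P\tilde s\tilde s'.$$
Finally, let $\Pi$ be the projection on $\mathcal H=\mathcal T+\mathrm{span}(s)$.

**Assumption 3.2.** (i) $p_{\theta,G}=p_0$ almost everywhere implies $\theta=\theta_0$; (ii) $\mathcal I$ is nonsingular.

**Assumption 3.3.** There is an $a\in(0,1]$ such that $|A\nu|+|\dot A\nu|\le F\|A\nu\|^a$ for all $\nu=G-G_0$ with $G\in\mathcal G$.

**Assumption 3.4.** There are $z_\circ\in\mathbf R$, $g_\circ\in L^2(P)$, a continuous function $m$ on $Z$, and a bounded operator $S$ on $L^2(P)$ such that
$$\kappa_z=m(z)g_\circ+(z-z_\circ)S\kappa_z\qquad(z\in Z).\tag{1}$$
The spectral radius of $S$ times $\max_{z\in Z}|z-z_\circ|$ is less than one.

Assumption 3.3 makes the log likelihood approximately quadratic. It compares functions of the data, and does not require $G$ to be estimable at a polynomial rate. Assumption 3.4 is the structural condition. For exponential kernels it comes from $e^{zx}=1+z\int_0^xe^{zt}dt$. Neither assumption restricts how well $w$ can be approximated by scores.

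**Theorem 3.1.** *Let Assumptions 3.1–3.4 hold.*

*(i) If $G_0$ has infinite support, then $\mathcal C=\mathcal T$. Moreover, $\mathcal T$ is the closed span of the scores $A(hG_0)$, with $h$ bounded and $\int h\,dG_0=0$.*

*(ii) If $\mathcal C=\mathcal T$, then for all $t_n=O_P(1)$ and $f\in L^2(P)$,*
$$\sqrt n(\hat\theta-\theta_0)=\mathcal I^{-1}\mathbb G_n\tilde s+o_P(1),\tag{2}$$
$$pl_n(\theta_0+t_n/\sqrt n)-pl_n(\theta_0)=t_n'\mathbb G_n\tilde s-\tfrac12t_n'\mathcal It_n+o_P(1),\tag{3}$$
$$\sqrt n\,(P_{\hat\theta,\hat G}f-Pf)=\mathbb G_n\Pi f+o_P(1).\tag{4}$$

*(iii) If $\mathcal C\neq\mathcal T$, then $\sqrt n(\hat\theta-\theta_0)$ converges in law to $\mathcal I^{-1}\langle g^*,\tilde s\rangle$. Here $g^*$ is the unique maximizer of $\mathbb W(g)-\|g\|^2/2$ over $\mathrm{span}(s)+\mathcal C$, for an isonormal Gaussian process $\mathbb W$.*

When $G_0$ has infinite support, part (i) identifies $\mathcal T$ as the usual nuisance tangent space. The influence functions in (2) and (4) are therefore the efficient ones.

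**Corollary 3.1.** *In case (ii), the profile likelihood ratio statistic for a true hypothesis fixing $r$ coordinates of $\theta$ converges to $\chi_r^2$. In addition, $2\{pl_n(\hat\theta)-pl_n(\hat\theta+t/\sqrt n)\}\to t'\mathcal It$ in probability for every $t\in\mathbf R^d$.*

### 3.2 The Local Parameter Space

The local parameter space for $G$ is the compact convex set
$$K_n=\{\sqrt n\,A(G-G_0):G\in\mathcal G\}.$$
Fix an orthonormal basis $(\phi_j)$ of $\mathcal H$, and let $\xi_{n,m}=\sum_{j\le m}(\mathbb G_n\phi_j)\phi_j$. Note that $E\langle\xi_{n,m},f\rangle^2\le\|f\|^2$ for every $f\in L^2(P)$. For a sequence $m_n$, put
$$\xi_n=\xi_{n,m_n},\qquad Q_n(g)=\langle\xi_n,g\rangle-\|g\|^2/2.$$
Let $\tilde g_n$ be the projection of $\xi_n$ on $\mathrm{span}(s)+K_n$. We first replace the likelihood by $Q_n$.

**Lemma 3.1.** *Under Assumptions 3.1–3.3, one can choose $m_n\to\infty$ so that:*

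*(i) $\sqrt n(\hat\theta-\theta_0)=\mathcal I^{-1}\langle\tilde g_n,\tilde s\rangle+o_P(1)$ and $\|\sqrt n(p_{\hat\theta,\hat G}/p_0-1)-\tilde g_n\|=o_P(1)$;*

*(ii) $pl_n(\theta_0+t_n/\sqrt n)-\ell_n(\theta_0,G_0)=\max_{e\in K_n}Q_n(t_n's+e)+o_P(1)$ whenever $t_n=O_P(1)$.*

The norm of $\tilde g_n$ typically diverges, so $K_n$ cannot simply be replaced by its limit $\mathcal C$. The next result is the core of the paper. It bounds the residual of the projection in every direction, although the norm of the residual may also diverge.

**Theorem 3.2.** *Let Assumptions 3.1 and 3.4 hold, and let $t_n=O_P(1)$. Let $e_n$ be the projection of $\xi_n-t_n's$ on $K_n$, and $R_n=\xi_n-t_n's-e_n$. Then $\langle R_n,e_n\rangle=O_P(1)$ and*
$$\lim_{M\to\infty}\limsup_{n\to\infty}\sup_{\|f\|\le1}P(|\langle R_n,f\rangle|>M)=0.\tag{5}$$
*If $\mathcal C=\mathcal T$, then $\langle R_n,f\rangle=o_P(1)$ for every $f\in\mathcal T$.*

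To describe the proof, associate with $q\in L^2(P)$ the function $\psi_q(z)=\langle q,\kappa_z\rangle$. Then $\psi_1=1$ and $\int\psi_qdG_0=Pq$. If $\psi_q\ge0$, the model implies the moment inequality $\int\psi_qdG\ge0$. In local units its noise is at most $\|q\|$ and its slack is $\sqrt nPq$. For continuous $f$ on $Z$, define
$$N_n(f)=\inf\{\|q\|+\sqrt n\,Pq:\ |f|\le\psi_q\text{ on }Z\}.\tag{6}$$
Allowing only constant $q$ would give a multiple of the order unit norm of the AM space $C(Z)$.

If $N_n(\psi_x)$ is small, nearly binding inequalities prevent the estimator from moving in the direction $x$. If the dual norm of $x$ is small, the estimator moves freely in that direction. Lemma A.1 shows that few directions lie between these extremes. Its singular value estimate is a displacement argument of the kind used by Beckermann and Townsend (2017).

## 4 Further Applications

### 4.1 Binary Choice

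A unit with covariates $W$ makes at least one and at most $T$ binary choices. Whether another choice is observed may depend on $W$ and on the history $h$ of earlier choices. After history $h$, the log odds of choosing one are $\alpha+\theta'b(h,W)$. The effect $\alpha\in[-\infty,\infty]$ is independent of $W$, and its distribution is unrestricted. This covers static and dynamic panel logit models, as well as discrete time durations with logit hazards. We set $z=e^\alpha/(1+e^\alpha)\in Z=[0,1]$.

**Theorem 4.1.** *Suppose that $b$ is bounded, $G_0((0,1))>0$, and $\Theta$ is as in Assumption 3.1(i). Suppose that the law of $\theta_0'b(\emptyset,W)$ dominates a positive multiple of Lebesgue measure on some interval. If Assumption 3.2 holds, then so do the conclusions of Theorem 3.1.*

### 4.2 Gaussian Location Mixtures

The next result has no structural parameter. It applies, for example, to all moments of $\hat G$ and to the fitted distribution function at any point.

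**Theorem 4.2.** *Let $X$ given $z$ be $N(z,1)$, and let $G_0$ have infinite support in $Z=[-B,B]$. Then $\sqrt n(P_{\hat G}f-\mathbb P_nf)=o_P(1)$ for every $f\in L^2(P)$.*

## Appendix

The letters $C$ and $c$ denote positive constants that do not depend on $n$ and may change between occurrences.

### A.1 Local Parameter Space

Call a seminorm $N$ on $C(Z)$ a *lattice seminorm* if $|f|\le|f'|$ implies $N(f)\le N(f')$. It is continuous, since $N(f)\le N(1)\|f\|_\infty$. For $x,y\in L^2(P)$, write
$$N(x)=N(\psi_x),\qquad N^*(y)=\sup\{\langle x,y\rangle:N(x)\le1\}.$$
Define the *transition set*
$$\mathcal B(N)=\{y:N(y)\le1,\ N^*(y)\le1\}.$$
It lies in the unit ball, because $\|y\|^2\le N(y)N^*(y)$. Formula (6) defines a lattice seminorm, and $N_n(f)\ge\sqrt n\int|f|dG_0$.

**Proof of Theorem 3.2.** Drop the index $n$ from $N_n,e_n,R_n$. Put $\zeta=\xi_n-t_n's$ and $\Delta=\langle R,e\rangle$. Since $PR=0$, the first order condition for the projection reads
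$$\sqrt n\,\psi_R(z)\le\Delta\qquad(z\in Z).\tag{7}$$
Integrating against $G_0$ gives $\Delta\ge0$.

*Step 1: splitting the noise.* By Lemma A.1 and $E|\langle\xi_n,u\rangle|\le\|u\|$, for every deterministic $\lambda>0$,
$$E\sup_{y\in\mathcal B(N/\lambda)}\langle\xi_n,y\rangle\le C_0.$$
The contribution of $t_n's$ is at most $\|t_n's\|$. So, given $\eta>0$, there is an $L_0$, independent of $n$ and $\lambda$, such that $\sup_{y\in\mathcal B(N/\lambda)}\langle\zeta,y\rangle<L_0$ with probability at least $1-\eta$ for large $n$. Take $\lambda=8L_0$ and $L=8L_0^2$. On this event, Lemma A.2 applied to $N/\lambda$ gives
$$\zeta=\alpha+\beta,\qquad N^*(\alpha)\le1/8,\qquad N(\beta)\le L.$$
Set $y=e-\alpha=\beta-R$.

*Step 2: two consequences of positivity.* Write $e=\sqrt nA(G-G_0)$. If $|\psi_x|\le\psi_q$, then
$$\langle x,e\rangle\le\sqrt n\int\psi_q\,d(G+G_0)=\langle q,y\rangle+\langle q,\alpha\rangle+2\sqrt nPq.$$
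Because $\psi_q\ge0$, we have $N(q)\le\|q\|+\sqrt nPq$. Taking the infimum over $q$ yields
$$N^*(e)\le2+\|y\|+N^*(\alpha).\tag{8}$$

Next suppose $|\psi_\beta|\le\psi_q$. By (7),
$$|\psi_R|\le2\Delta/\sqrt n-\psi_R\le\psi_{q'},\qquad q'=2\Delta/\sqrt n+y+q.$$
Also $\sqrt nPy=\sqrt nP\beta\le N(\beta)$. Inserting $q'$ in (6) and taking the infimum over $q$ yields
$$N(R)\le4\Delta+\|y\|+2N(\beta).\tag{9}$$

*Step 3: closing the estimate.* Expand $\|y\|^2=\langle e-\alpha,\beta-R\rangle$ and use (8) and (9):
$$\|y\|^2+\Delta=\langle e,\beta\rangle-\langle\alpha,\beta\rangle+\langle\alpha,R\rangle\le\frac\Delta2+\Big(L+\frac18\Big)\|y\|+\frac52L.$$
Hence $\|y\|$ and $\Delta$ are bounded by constants depending only on $L$. As $\eta$ was arbitrary, $\Delta$, $N^*(e)$ and $N(R)$ are all $O_P(1)$.

*Step 4: a deterministic direction.* Let $\|f\|\le1$. Lemma A.2 gives a deterministic decomposition $f=\alpha'+\beta'$ with $N^*(\alpha')+N(\beta')\le2$. Then
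$$\|\beta'\|^2=\langle f,\beta'\rangle-\langle\alpha',\beta'\rangle\le\|\beta'\|+1,$$
so $\|\beta'\|\le2$. Therefore
$$|\langle R,f\rangle|=|\langle R,\alpha'\rangle+\langle\zeta,\beta'\rangle-\langle e,\beta'\rangle|\le2N(R)+|\langle\xi_n,\beta'\rangle|+2\|t_n's\|+2N^*(e).$$
Since $E\langle\xi_n,\beta'\rangle^2\le4$, this proves (5).

Finally, let $f\in\mathcal T=\mathcal C$ and $\eta>0$. Choose $x=\lambda A(G-G_0)$, with $\lambda>0$ and $G\in\mathcal G$, such that $\|f-x\|\le\eta$. By (7),
$$\langle R,f\rangle\le\lambda\Delta/\sqrt n+\langle R,f-x\rangle.$$
Let $n\to\infty$ and then $\eta\to0$, using (5). The positive part of $\langle R,f\rangle$ is thus $o_P(1)$. The same holds for $-f$. ∎

**Lemma A.1.** *Under Assumptions 3.1 and 3.4, there is a constant $C_0$ with the following property. For every lattice seminorm $N$, there are orthonormal vectors $u_j$ and numbers $d_j\geq0$, with $\sum_jd_j\le C_0$, such that each $y\in\mathcal B(N)$ equals $\sum_jc_ju_j$ with $|c_j|\le d_j$.*

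**Proof.** By the spectral radius formula, fix $J$ with $\|S^J\|\max_Z|z-z_\circ|^J\le1/2$.

*Step 1: singular values are separated.* Let $\varpi$ be any finite measure on $Z$. Define the Hilbert–Schmidt operator $\Psi:L^2(P)\to L^2(\varpi)$ by $\Psi x=\psi_x$. Iterating (1) gives
$$\Psi x(z)=m(z)\sum_{i<J}(z-z_\circ)^i\langle x,S^ig_\circ\rangle+(z-z_\circ)^J\,(\Psi S^{*J}x)(z).$$
The first term has rank at most $J$. The singular values of $\Psi$ therefore satisfy $\sigma_{j+J}\le\sigma_j/2$. In particular, for any integer $l\ge0$, at most $J(2l+1)$ of them lie in $[2^{-l},2^l]$.

*Step 2: a change of density.* Take $y_1,\dots,y_r\in\mathcal B(N)$. The functional $\psi_x\mapsto\langle x,y_i\rangle$ is dominated by $N$. By the Hahn–Banach and Riesz theorems, there is a signed measure $\nu_i$ with
$$\langle x,y_i\rangle=\int\psi_xd\nu_i,\qquad \Big|\int f\,d\nu_i\Big|\le N(f)\quad(f\in C(Z)).$$
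The lattice property upgrades the second bound to $\int|f|\,d|\nu_i|\le N(f)$.

Put $\mu=\sum_i|\nu_i|$ and $\rho=\sum_i|\psi_{y_i}|+\epsilon$, where $\epsilon>0$ is so small that $\int\rho\,d\mu\le2r^2$. Apply Step 1 with $d\varpi=d\mu/\rho$. We have $\|\Psi y_i\|^2_{L^2(\varpi)}\le2r^2$. Moreover $y_i=\Psi^*f_i$, where $f_i=\rho\,d\nu_i/d\mu$ satisfies $\|f_i\|^2_{L^2(\varpi)}\le2r^2$.

The first bound controls the component of $y_i$ along singular values above $2^l$. The second controls the component along singular values below $2^{-l}$, including the kernel of $\Psi$. Thus all the $y_i$ are within $2r2^{-l}$ of a common subspace of dimension at most $J(2l+1)$.

*Step 3: greedy selection.* We use a volume comparison, as in the analysis of greedy bases (DeVore, Petrova and Wojtaszczyk, 2013). Recursively, let
$$d_j=\sup_{y\in\mathcal B(N)}\mathrm{dist}\big(y,\mathrm{span}(y_1,\dots,y_{j-1})\big)\le1.$$
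Stop if $d_j=0$. Otherwise choose $y_j\in\mathcal B(N)$ at distance at least $d_j/2$ from that span. The $d_j$ are nonincreasing, so $y_1,\dots,y_r$ span a parallelepiped of volume at least $(d_r/2)^r$.

For $r\ge2J$, take $l=\lfloor r/(4J)-1/2\rfloor$, so that $J(2l+1)\le r/2$. The operator with columns $y_1,\dots,y_r$ has norm at most $\sqrt r$. By Step 2, at least half of its $r$ singular values are at most $2r^{3/2}2^{-l}$. The volume is the product of the singular values, whence
$$d_r\le4r^{3/2}2^{-l/2}.$$
This bound is summable and depends only on $J$. Take $(u_j)$ to be the Gram–Schmidt orthonormalization of $(y_j)$. ∎

**Lemma A.2.** *For every lattice seminorm $N$ and every $\zeta\in L^2(P)$,*
$$\inf\{N^*(\alpha)+N(\beta):\alpha+\beta=\zeta\}\le\sup_{y\in\mathcal B(N)}\langle\zeta,y\rangle.$$

**Proof.** The left side is a seminorm $H(\zeta)$, and it is continuous because $H\le N$. Choose $y$ with $\langle\zeta,y\rangle=H(\zeta)$ and $\langle\cdot,y\rangle\le H$. From $H\le N$ we get $N^*(y)\le1$. From $H\le N^*$ and $N^{**}=N$ we get $N(y)\le1$. ∎

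### A.2 Limit Distributions

**Proof of Theorem 3.1.** *(i)* If $\mathcal C\ne\mathcal T$, separation gives a nonzero $q\in\mathcal T$ with $\langle q,e\rangle\ge0$ for all $e\in\mathcal C$. Then $\psi_q\ge0$ and $\int\psi_qdG_0=Pq=0$. The function $\psi_q$ is analytic near $Z$. It does not vanish identically, since $q$ is not orthogonal to $\mathcal T$. So $G_0$ is concentrated on its finitely many zeros.

Similarly, if $q\in\mathcal T$ is orthogonal to all the scores $A(hG_0)$, then $\psi_q$ equals the constant $Pq=0$ on the support of $G_0$. If that support is infinite, analyticity forces $q=0$.

*(ii)* Let $e_t$ be the projection of $\xi_n-t's$ on $K_n$, and let $R_t$ be the residual. Put $M_n(t)=Q_n(t's+e_t)$, which is the maximum in Lemma 3.1(ii). Orthogonality gives
$$M_n(t)=Q_n(t'\tilde s)+Q_n(t'w+e_t).$$
Bound the concave function $Q_n$ by its tangents at $e_0$ and at $t'w+e_t$. Since $\langle R_0,e_t-e_0\rangle\le0$ and $\langle R_t,e_0-e_t\rangle\le0$, we obtain
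$$t'\langle R_t,w\rangle\le M_n(t)-M_n(0)-t'\langle\xi_n,\tilde s\rangle+\tfrac12t'\mathcal It\le t'\langle R_0,w\rangle.\tag{10}$$
For $t=t_n$, both ends are $o_P(1)$ by Theorem 3.2. Also $\langle\xi_n,f\rangle=\mathbb G_n\Pi f+o_P(1)$ for each $f$, because $m_n\to\infty$. Lemma 3.1(ii) now gives (3).

Write $\tilde g_n=\tilde t's+e_{\tilde t}$, so that $\tilde t=\mathcal I^{-1}\langle\tilde g_n,\tilde s\rangle$. Since $M_n(\tilde t)\ge M_n(0)$, the upper bound in (10) shows that $\tilde t=O_P(1)$. Theorem 3.2 therefore applies to $R_{\tilde t}$. The first order condition in $t$ gives $\langle R_{\tilde t},s\rangle=0$. Hence, for every $f\in L^2(P)$,
$$\langle\xi_n-\tilde g_n,f\rangle=\langle R_{\tilde t},\Pi f\rangle=o_P(1).$$
Together with Lemma 3.1(i), this proves (4). The choice $f=\tilde s$ proves (2).

*(iii)* Take $q$ as in the first paragraph of part (i). Let $\mathcal V$ be spanned by the derivatives $\partial_z^j\kappa_z$ at the zeros of $\psi_q$ in $Z$, with $j\geq0$ less than the multiplicity of the zero. Let $\Pi_{\mathcal V}$ be the projection on $\mathcal V$. Then
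$$a_z=(\kappa_z-\Pi_{\mathcal V}\kappa_z)/\psi_q(z)$$
extends to an analytic curve in $L^2(P)$, and $AG_0\in\mathcal V$. For $e=\lambda A(G-G_0)$ with $\lambda>0$,
$$e-\Pi_{\mathcal V}e=\lambda\int a_z\psi_q(z)\,dG(z),\qquad\lambda\int\psi_q\,dG=\langle q,e\rangle\le\|q\|\|e\|.$$
Nonsingularity of $\mathcal I$ gives $|t|+\|e\|\le C\|t's+e\|$ for $e\in\mathcal T$. So $\mathcal K=\mathrm{span}(s)+\mathcal C$ is closed. Its unit ball lies in the sum of a bounded finite dimensional set and a multiple of the closed convex hull of $\{0\}\cup\{a_z\}$. In particular, this ball is compact.

For a functional $L$, write $|L|_{\mathcal K}$ for the supremum of $|L|$ over that ball. Let $\Pi_m$ be the projection on $\phi_1,\dots,\phi_m$. For $m'\ge m$ we have $E\langle\xi_{n,m'}-\xi_{n,m},x\rangle^2\le\|(\Pi-\Pi_m)x\|^2$. Bound a supremum over $z$ by the value at one point plus the integral of the absolute derivative. Dominated convergence then gives
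$$\sup_n\sup_{m'\ge m}E|\xi_{n,m'}-\xi_{n,m}|_{\mathcal K}\to0\qquad(m\to\infty).\tag{11}$$
The same holds with independent standard normal variables in place of the $\mathbb G_n\phi_j$. This provides a version of $\mathbb W$ that is linear on $\mathcal K$ and continuous on its unit ball. Compactness and strict concavity show that $g^*$ exists and is unique.

Suppose $g$ and $g'$ maximize $L-\|\cdot\|^2/2$ and $L'-\|\cdot\|^2/2$, for linear $L$ and $L'$, over the same convex subset of $\mathcal K$ containing zero. Strong concavity gives $\|g\|\le|L|_{\mathcal K}$ and
$$\|g-g'\|^2\le|L-L'|_{\mathcal K}\,(|L|_{\mathcal K}+|L'|_{\mathcal K}).$$
By (11), truncating $\xi_n$ or $\mathbb W$ at a fixed $m$ changes the maximizers by an amount that tends to zero in probability as $m\to\infty$, uniformly in large $n$.

For fixed $m$, the vector $\xi_{n,m}$ is asymptotically standard normal. The sets $\mathrm{span}(s)+K_n$ increase to a dense subset of $\mathcal K$, so their projections converge pointwise to the projection on $\mathcal K$. All these projections are 1-Lipschitz. Hence $\tilde g_n\to g^*$ in law, and Lemma 3.1(i) completes the proof. ∎

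**Proof of Corollary 3.1.** The restricted model inherits the assumptions, and its efficient score is the corresponding subvector of $\tilde s$. Insert (2) for each model into (3) and subtract. The second claim also follows from (2) and (3). ∎

### A.3 Quadratic Approximation

We use two published inequalities.

The first is Theorem 1 of Wong and Shen (1995). There are constants $c_1,\dots,c_4>0$ with the following property. Suppose a class of densities has Hellinger bracketing entropy $H$, and
$$\int_{\epsilon^2/256}^{\sqrt2\epsilon}H^{1/2}(u/c_3)\,du\le c_4\sqrt n\,\epsilon^2.$$
Then, with probability at least $1-4e^{-c_2n\epsilon^2}$, every member at Hellinger distance at least $\epsilon$ from $p_0$ has log likelihood ratio below $-c_1n\epsilon^2$.

The second is Lemma 3.4.2 of van der Vaart and Wellner (1996). Suppose a class satisfies $\|f\|<\sigma$ and $\|f\|_\infty\le M$, and put $J_\sigma=\int_0^\sigma(1+\log N_{[\,]}(u))^{1/2}du$, with brackets in $L^2(P)$. Then
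$$E\sup_f|\mathbb G_nf|\le CJ_\sigma\{1+MJ_\sigma/(\sigma^2\sqrt n)\}.$$

**Proof of Lemma 3.1.** For $(\theta,G)\in\Theta\times\mathcal G$, write
$$\delta=\theta-\theta_0,\quad\nu=G-G_0,\quad r=p_{\theta,G}/p_0-1,\quad g=\sqrt n(\delta's+A\nu).$$
Taylor's theorem gives
$$r=\delta's+A\nu+\delta'\dot A\nu+O(|\delta|^2F).\tag{12}$$
Put $b=a/20$ and $E_n=\{F\le n^b\}$. With probability tending to one, all observations lie in $E_n$. The integral $P(F^21_{E_n^c})$ decays faster than every power of $n$.

*Step 1: entropy.* By Assumption 3.1(ii), the $j$th Chebyshev coefficient of $\kappa_\theta(x,\cdot)$ is at most $CF(x)e^{-cj}$. Discretize $\theta$ and the first $C\log(1/\epsilon)$ Chebyshev moments of $G$, in the manner of Ghosal and van der Vaart (2001). For $\epsilon\le1/2$, this partitions $\Theta\times\mathcal G$ into at most $\exp\{C\log^2(1/\epsilon)\}$ cells. On each cell, $r$, $A\nu$ and $\delta's$ oscillate by at most $\epsilon F$. In particular, the Hellinger bracketing entropy is $O(\log^2(1/\epsilon))$.

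*Step 2: localization.* Apply the first inequality with $\epsilon=n^{-1/2}\log^2n$. With probability tending to one, every pair with
$$\ell_n(\theta,G)\ge\ell_n(\theta_0,G_0)-\log n\tag{13}$$
satisfies $\|\sqrt{1+r}-1\|\le\epsilon$. Splitting the integral over $E_n$ and its complement gives $\sqrt n\|r\|\le Cn^{b/2}\log^2n$.

By compactness of $\Theta\times\mathcal G$ and Assumption 3.2(i), $\delta\to0$ uniformly over these pairs. Then $\|A\nu\|\to0$ by (12), and $\|\dot A\nu\|\to0$ by Assumption 3.3. Taking inner products with $\tilde s$ in (12) gives $\langle r,\tilde s\rangle=\mathcal I\delta+o(|\delta|)$. Consequently (13) implies
$$\sqrt n(|\delta|+\|A\nu\|)\le Cn^{b/2}\log^2n=o(n^b).\tag{14}$$

*Step 3: expansion.* Let $\mathcal L_n=\{(\theta,G):\sqrt n(|\delta|+\|A\nu\|)\le n^b\}$. On $\mathcal L_n$, Assumption 3.3 and (12) give
$$|r|\le CFn^{-9b},\qquad|\sqrt n\,r-g|\le CFn^{-8b},\qquad\|g\|\le Cn^b.\tag{15}$$
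Consider the classes $(\sqrt n\,r-g)1_{E_n}$ and $\sqrt n\,r^21_{E_n}$. Their $L^2$ norms are $O(n^{-7b})$. Their sup norms are $O(n^{-7b})$ and $O(n^{1/2-16b})$, respectively. For $\sigma=Cn^{-7b}$, Step 1 gives $J_\sigma\le C\sigma\log n$. The second inequality thus shows that, uniformly on $\mathcal L_n$,
$$\mathbb G_n(\sqrt n\,r)=\mathbb G_ng+o_P(1),\qquad n\mathbb P_nr^2=\|g\|^2+o_P(1).$$
On $E_n$ we have $\log(1+r)=r-\tfrac12r^2\{1+O(n^{-8b})\}$. Since $Pr=0$,
$$\sup_{\mathcal L_n}\big|\ell_n(\theta,G)-\ell_n(\theta_0,G_0)-\mathbb G_ng+\|g\|^2/2\big|=o_P(1).\tag{16}$$

*Step 4: choice of $m_n$.* Let $\Pi_m$ be the projection on $\phi_1,\dots,\phi_m$, and fix $z_1\in Z$. Then
$$E\sup_z|\mathbb G_n\kappa_z-\langle\xi_{n,m},\kappa_z\rangle|\le\|(\Pi-\Pi_m)\kappa_{z_1}\|+\int_Z\|(\Pi-\Pi_m)\partial_z\kappa_z\|\,dz.$$
The right side does not depend on $n$ and tends to zero as $m\to\infty$. Choose $m_n\to\infty$ so that it, and $\|(\Pi-\Pi_{m_n})s\|$, are at most $1/n$. Then (16) holds with $\langle\xi_n,g\rangle$ in place of $\mathbb G_ng$.

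*Step 5: comparison of maximizers.* Let $\hat g$ correspond to $(\hat\theta,\hat G)$, which satisfies (13). Put $D_n=\|\tilde g_n-\hat g\|$ and $g_1=\hat g+(\tilde g_n-\hat g)/(1\vee D_n)$. Recall that $|t|+\|e\|\le C\|t's+e\|$ for $e\in\mathcal T$. By (14) and convexity, $g_1$ corresponds to a point of $\mathcal L_n$ with probability tending to one. Therefore (16) and strong concavity give
$$o_P(1)\ge Q_n(g_1)-Q_n(\hat g)\ge\frac{Q_n(\tilde g_n)-Q_n(\hat g)}{1\vee D_n}\ge\frac{D_n^2}{2(1\vee D_n)}.$$
Thus $D_n=o_P(1)$ and $Q_n(\tilde g_n)-Q_n(\hat g)=o_P(1)$. Part (i) follows from (15) and $\langle\hat g,\tilde s\rangle=\mathcal I\sqrt n(\hat\theta-\theta_0)$.

For part (ii), (16) shows that $(\theta_0+t_n/\sqrt n,G_0)$ satisfies (13) with probability tending to one. So does the maximizer over $G$ at that value of $\theta$. Repeat the preceding argument on the convex set $t_n's+K_n$. ∎

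### A.4 Applications

We use the following standard fact. Let $\Omega\subset\mathbf C$ be a bounded domain containing a nondegenerate compact real interval $I$ and a compact set $K$. If $f$ is holomorphic on $\Omega$ with $|f|\le M$, then
$$\sup_I|f|\le C\|f\|_{L^2(I)}^{2/3},\qquad\sup_K|f|\le C\|f\|_{L^2(I)}^{a},\tag{17}$$
where $C$ and $a>0$ depend only on $\Omega,I,K,M$. The first bound holds because Cauchy's estimate makes $f$ Lipschitz on $I$. The second then follows from the two-constants theorem (Ransford, 1995, Section 4.3). That theorem gives $|f|\le(\sup_I|f|)^\omega M^{1-\omega}$, where $\omega$ is the harmonic measure of $I$ in $\Omega\setminus I$.

**Proof of Theorem 2.1.** Write $\lambda_\theta=\exp(\theta'b)$ with $b$ bounded, and $\Lambda_0=\Lambda_{\theta_0}$. Put $U=\Lambda_0(Y,W)$ and $U^c=\Lambda_0(T^c,W)$. Both are at most some constant $\bar u$. Let
$$L_\nu(u)=\int e^{-zu}d\nu(z),\qquad L_0=L_{G_0},\qquad f_0=-L_0',\qquad y(u)=P(U^c\ge u).$$
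The functions $L_0$ and $f_0$ are bounded above and away from zero on $[0,\bar u]$. The sublaw of $U$ is $f_0(u)y(u)du$ on $\{D=1\}$, and $L_0(u)P(U^c\in du)$ on $\{D=0\}$. Moreover
$$\kappa_z=D\,\frac{ze^{-zU}}{f_0(U)}+(1-D)\frac{e^{-zU}}{L_0(U)}.$$
Assumption 3.1 holds with constant $F$. We verify the other three, and then apply Theorem 3.1 and Corollary 3.1.

*Assumption 3.3.* For $\nu=G-G_0$, both $A\nu$ and $\dot A\nu$ are combinations of $L_\nu(U)$, $L_\nu'(U)$ and $L_\nu''(U)$ with bounded coefficients. Choose $u_1>0$ with $y(u_1)>0$. Then $\|A\nu\|^2\ge c\int_0^{u_1}(L_\nu')^2du$. Apply (17) to $L_\nu'$, with $K$ a disc containing $[0,\bar u]$ in its interior. Cauchy's estimate and $L_\nu(0)=0$ bound the other two functions.

*Assumption 3.4.* Let $\mathsf Vh(u)=\int_0^uh$. Since $y$ is nonincreasing, $\sqrt y\,|\mathsf V^jh|\le\mathsf V^j(\sqrt y\,|h|)$. So $\mathsf V^j$ has norm at most $\bar u^j/j!$ on $L^2(y\,du)$. For $f\in L^2(P)$, define
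$$f^\flat(u)=f_0(u)E[f\,|\,U=u,D=1],\qquad f^\sharp=Pf-\mathsf Vf^\flat,$$
$$Sf=D\,\frac{f^\sharp(U)}{f_0(U)}-(1-D)\frac{\mathsf Vf^\sharp(U)}{L_0(U)}.$$
The Cauchy–Schwarz inequality gives $\|Sf\|\le C\|f^\sharp\|_{L^2(y\,du)}\le C\|f\|$. Also $PSf=0$ and $(Sf)^\flat=f^\sharp$, so $(Sf)^\sharp=-\mathsf Vf^\sharp$. Hence $\|S^{j+1}\|\le C\bar u^j/j!$, and $S$ has spectral radius zero. Finally $\kappa_z^\sharp(u)=e^{-zu}$, which gives
$$\kappa_z=(1-D)/L_0(U)+zS\kappa_z.$$
So far the form of $b$ has played no role, which justifies Remark 2.1.

*Assumption 3.2(i).* Suppose $p_{\theta,G}=p_0$. For almost every covariate value $x$, we have $L_G(\Lambda_\theta(t,x))=L_0(\Lambda_0(t,x))$ on an interval from zero to beyond $\tau_{k-1}$. Differentiating at $t=0$ shows that $(\beta-\beta_0)'W$ is constant, so $\beta=\beta_0$. Then $L_G=L_0$ near zero, and hence everywhere by analyticity. Since $L_0$ is strictly decreasing, $\gamma=\gamma_0$.

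*Assumption 3.2(ii).* Suppose $v's\in\mathcal T$ for $v=(v_2,\dots,v_k,v_\beta)$, and put $v_1=0$. Then $v's$ is a function of $(U,D)$. Define $\rho_x$ by
$$\rho_x(\Lambda_0(t,x))=v'\partial_\theta\Lambda_\theta(t,x)\big|_{\theta=\theta_0}.$$
This function vanishes at zero and has slope $v_j+v_\beta'x$ on the image of the $j$th time interval. On $\{D=1\}$,
$$f_0(U)\,v's=(\rho_Wf_0)'(U).$$
Integrating from zero shows that, for almost all $x$ and $x'$, we have $\rho_x=\rho_{x'}$ on the common range of observable $u$. Comparing slopes at zero gives $v_\beta=0$.

If $j$ were the first index with $v_j\ne0$, then $\rho_x$ would leave zero exactly at $\Lambda_0(\tau_{j-1},0)e^{\beta_0'x}$. By Assumption 2.1(ii), this point lies inside the observable range for $x$. It would therefore be the same for almost all $x$, contradicting Assumption 2.1(iii). Thus $v=0$. ∎

**Proof of Theorem 4.1.** At a history with $v=\exp\{\theta'b(h,W)\}$, the probability of choosing one is
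$$\pi_v(z)=\frac{zv}{1-z+zv}.$$
The values of $v$ lie in a compact subset of $(0,\infty)$, so the poles stay away from $[0,1]$. All path probabilities under $P$, given $W$, are bounded below. Hence Assumption 3.1 holds with constant $F$.

*Assumption 3.4.* Let $\mathsf Df(z)=\{f(z)-f(\tfrac12)\}/(z-\tfrac12)$. Direct calculation gives
$$\mathsf D\pi_v=\frac{2v}{1+v}-2\,\frac{v-1}{v+1}\,\pi_v.$$
Fix $W$ and $\theta=\theta_0$, and let $k_z(h)$ be the probability of history $h$. As coordinates for a measure on paths, use its total mass and the masses of the histories $(h,1)$, ordered by length. Since $k_z(h,1)=k_z(h)\pi_v(z)$,
$$\mathsf Dk_z(h,1)=-2\,\frac{v-1}{v+1}\,k_z(h,1)+\frac{2v}{1+v}\,k_z(h)+\pi_v(\tfrac12)\,\mathsf Dk_z(h).$$
By induction, $\mathsf D$ acts on the coordinates through a triangular matrix of order at most $2^T$, with bounded entries. Its diagonal entries have modulus at most some $\varrho\in[1,2)$, uniformly in $W$. The $j$th power of this matrix therefore has norm at most $Cj^{2^T}\varrho^j$.

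Let $S$ apply this matrix, for each $W$, to the measure with density $f$ relative to the true conditional law. Then (1) holds with $z_\circ=1/2$, $m=1$ and $g_\circ=\kappa_{1/2}$. The spectral radius is less than two, as required.

*Assumption 3.3.* For $\nu=G-G_0$, the function $f(\zeta)=\int\pi_\zeta(z)d\nu(z)$ is holomorphic and bounded by two on $\mathrm{Re}\,\zeta>0$. Let $Y_1$ be the first choice. Then $E[Y_1A\nu\,|\,W]=f(e^{\theta_0'b(\emptyset,W)})$, so $\|f\|_{L^2(I)}\le C\|A\nu\|$ for some interval $I$. By (17), $|f|\le C\|A\nu\|^a$ on a fixed contour in the right half-plane that encloses all values of $v$.

The probability of a path $(y_j)$ equals $H(-(1-z)/z)$, where
$$H(\zeta)=\prod_j\frac{v_j^{y_j}(-\zeta)^{1-y_j}}{v_j-\zeta}.$$
By Cauchy's formula, this probability is
$$H(\infty)-\frac1{2\pi i}\oint H(\zeta)\,\pi_\zeta(z)\,\frac{d\zeta}\zeta.$$
Both $H$ and its $\theta$-derivative are bounded on the contour. Integrating against $\nu$, which has total mass zero, verifies Assumption 3.3. ∎

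**Proof of Theorem 4.2.** Let $L_\nu(x)=\int e^{zx-z^2/2}d\nu(z)$ and $L_0=L_{G_0}$. Then $p_0=\varphi L_0$, where $\varphi$ is the standard normal density, and $A\nu=L_\nu/L_0$. The function $\log L_0$ is $B$-Lipschitz. We take $F(x)=\exp\{C(1+|x|)^{3/2}\}$, so that Assumption 3.1 holds.

*Assumption 3.3.* For $\nu=G-G_0$, we have $|L_\nu(\zeta)|\le2e^{B|\zeta|}$ on $\mathbf C$. By (17), $\sup_{[-1,1]}|L_\nu|\le C\|A\nu\|^{2/3}$. Apply Hadamard's three circles theorem to $L_\nu((\zeta+1/\zeta)/2)$, with radii $1$, $\varrho$ and $\varrho^{3/2}$, where $\varrho=2|x|+2$. With the maximum principle, this gives $|A\nu(x)|\le F(x)\|A\nu\|^{2/9}$.

*Assumption 3.4.* Put $Sf(x)=L_0(x)^{-1}\int_0^xf(t)L_0(t)dt$. Then
$$\kappa_z=e^{-z^2/2}/L_0+zS\kappa_z.$$
The map $f\mapsto fL_0$ is an isometry onto $L^2(\omega\,dx)$ with $\omega=\varphi/L_0$. For $t$ between $0$ and $x$, we have $\omega(x)/\omega(t)\le e^{-|x-t|^2/2+B|x-t|}$. Young's inequality on each half-line gives, for every $\lambda>0$,
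$$\|S^j\|\le\int_0^\infty\frac{u^{j-1}}{(j-1)!}\,e^{-u^2/4+Bu/2}\,du\le C_\lambda\lambda^{-j}.$$
So $S$ has spectral radius zero.

Finally, suppose $Pq=0$ and $q$ is orthogonal to $\mathcal T$. Then $\int q(x)\varphi(x-z)dx=0$ on $Z$, and $q=0$ by uniqueness of Laplace transforms. Hence $\Pi f=f-Pf$, and the claim is (4). ∎
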